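\documentclass[12pt]{amsart}

\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Col}{Col}

\title[Entropy of the hard ball gas]{Exponential lower bound on the topological \\ entropy of the hard ball gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
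We consider $N$ identical hard balls colliding elastically in a flat torus of dimension $d\geq 2$. The known upper bounds for the topological entropy of this system grow faster than exponentially in $N$. We prove that exponential growth does occur: for balls of polynomially small radius, the entropy is at least $2^{N/2}$ divided by a power of $N$. At every fixed density below close packing it is at least $\exp(N^c)$, so the topological entropy per particle diverges in the thermodynamic limit. The proof is based on tight clusters of discs that can collide in doubly exponentially many different orders, and on a method of reassembling such clusters in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We study how the topological entropy of the hard ball gas depends on the number $N$ of balls. Our main result, Theorem \ref{main}, contains two lower bounds. One of them applies to small balls and is exponential in $N$. The other applies at any fixed density below close packing and is a stretched exponential. Thus the topological entropy is not an extensive quantity, and it admits no polynomial bound. To our knowledge, estimates of this size were previously available only from above; see Remark \ref{compare}.

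\subsection{Entropy of the hard ball gas}
The Kolmogorov--Sinai entropy of a gas in equilibrium is expected to be proportional to $N$. See \cite{SC82,Che00} for rigorous results and \cite{BDPD97} for a computation of the entropy per particle by kinetic theory.

Topological entropy takes all trajectories into account, and much less is known about it. Burago, Ferleger and Kononenko \cite{BFKent} proved that it is finite for compact non-degenerate semi-dispersing billiards in manifolds of non-positive curvature. Their estimate goes through the largest possible number of collisions in a short time, so for hard balls it is superexponential in $N$. This leaves open whether the entropy itself grows linearly, polynomially or faster. For a single particle among random scatterers, van Beijeren and Dorfman \cite{BD02} argued that the topological pressure is governed by rare orbits. They pointed out that their reasoning does not carry over to interacting particles.

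\subsection{Clusters and steering}
It is known that tight clusters of balls can have exponentially many collisions. This alone does not produce entropy, for two reasons. Such clusters behave like billiards in polyhedral cones, where nothing is expanded. Moreover, they disperse after one use.

We deal with the first difficulty by spinning the cluster. The centrifugal effect is tuned so that it matters for only one pair of discs. The gap between these two discs then moves like a ball bouncing on a vibrating table, a classical source of horseshoes \cite{Hol82}, and it makes exponentially many binary choices.

To deal with the second difficulty we add two fast discs. They wind around the torus, and each winding number supplies a digit of control over the other discs. Polynomially many digits suffice to rebuild the cluster. The pieces are joined by a variational argument. The shadowing of collision chains by small balls is in the spirit of the anti-integrable limit \cite{BT16,Bol16}, but we need explicit dependence on the number of balls and prove it directly.

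\subsection{Numbers of collisions---earlier work}\label{review}
Let $\Col(N,d)$ be the maximum number of collisions of $N$ identical balls in $\R^d$, over evolutions without simultaneous collisions. Each evolution has finitely many collisions \cite{Vas79}, and the first uniform bound was given in \cite{BFKcol}. Burdzy \cite{Bur22} proved that, for $N\geq2$,
\begin{align}\label{burdzy}
\Col(N,d)\leq N^{C_dN}.
\end{align}
A cubic lower bound was found in \cite{BD19}. The bound $2^{\lfloor N/2\rfloor}$ is due to Burago and Ivanov \cite{BI} for $d\geq3$ and to Qiu \cite{Qiu} for $d=2$.

The part of our cluster that doubles the collision frequency from one level to the next (Steps 1 and 2 in Section \ref{cluster}) is a variant of Qiu's construction. The separation of scales used there is due to Burago and Ivanov. The description of collisions in a touching configuration by fixed reflections of the velocities is that of the pinned ball model \cite{ABD,BD22}.

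\subsection{Organization of the paper}
The results are stated in Section \ref{notdef}. Section \ref{cluster} constructs the clusters and Section \ref{steer} introduces the fast discs. Section \ref{join} joins the pieces into trajectories and ends with the proof of Theorem \ref{main}. Section \ref{comp} relates our bounds to earlier ones.

\section{Notation, definitions and the main results}\label{notdef}

We consider $N$ labelled balls of unit mass and radius $r$ in $\R^d$ or in $\T^d=\R^d/\Z^d$. If two balls with centers $x+r\nu$ and $x-r\nu$, $|\nu|=1$, have velocities $v_1$ and $v_2$, their \emph{approach speed} is $u=(v_2-v_1)\cdot\nu$. A collision changes the velocities to $v_1+u\nu$ and $v_2-u\nu$. The \emph{gap} of a pair is the distance between the centers minus $2r$.

A trajectory is \emph{regular} if it has finitely many collisions in bounded time intervals, all approach speeds are positive, and no ball touches two others at once. Disjoint pairs may collide at the same time. A regular trajectory has \emph{margin} $\mu>0$ if
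\begin{itemize}
\item all approach speeds are at least $\mu$;
\item any two collisions of the same ball are at least $\mu$ apart in time;
\item the gap of each pair at time $t$ is at least $\mu\min(1,\dist(t,E))$, where $E$ is the set of collision times of that pair.
\end{itemize}

\begin{definition}\label{defent}
A trajectory in $\T^d$ is \emph{normalized} if $\sum v_i=0$ and $\sum|v_i|^2=1$. Let $S(T,\eta)$ be the largest number of normalized regular trajectories on $[0,T]$ such that, for any two of them, the two positions of some ball are at least $\eta$ apart at some time. The \emph{topological entropy} is
\begin{align*}
h(N,r,d)=\lim_{\eta\downarrow0}\ \limsup_{T\to\infty}\ \frac1T\log S(T,\eta).
\end{align*}
\end{definition}

Our lower bounds do not depend on how singular trajectories are treated; see Remark \ref{compare} (iv). Let $\varrho_d$ be the optimal density of ball packings in $\R^d$.

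\begin{theorem}\label{main}
There is an absolute constant $A$ such that the following holds for every $d\geq2$.

(i) If $N$ is sufficiently large and $e^{-N/2}\leq r\leq N^{-A}$ then
\begin{align*}
N^{-A}\,2^{N/2}\leq h(N,r,d)\leq N^{C_dN}.
\end{align*}

(ii) Let $0<\varrho<\varrho_d$. If $N$ is sufficiently large and the balls have total volume $\varrho$ then
\begin{align*}
h(N,r,d)\geq\exp\big(N^{1/(Ad)}\big).
\end{align*}
\end{theorem}

The proof gives $A=5000$; we have not tried to optimize this value.

The \emph{list} of a ball is the sequence of its successive collision partners. The \emph{record} of a trajectory is the collection of the lists of all balls.

\begin{theorem}\label{records}
For $d\geq2$ and large $N$, regular trajectories of $N$ identical balls in $\R^d$ have at least $2^{2^{\lfloor N/2\rfloor-1}}$ different records.
\end{theorem}

The letters $c$ and $C$ denote positive absolute constants, and $C_d$ a constant depending on $d$; their values may change from line to line. For $x\in\R^2$, we write $x^\perp$ for $x$ rotated by $\pi/2$.

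\section{Clusters with many records}\label{cluster}

\begin{theorem}\label{clusters}
Let $k$ be large and $m=2k+2$. There are vectors $V_1,\dots,V_m\in\R^2$ with $|V_i|\leq2m$ and $|V_i-V_j|\geq1$ for $i\neq j$, and a family $\calC$ of at least $2^{2^k}$ trajectories $(x_i(t))$, $t\in\R$, of $m$ discs of diameter $1$ in $\R^2$, with the following properties.

(i) The total momentum is zero, $|x_i(0)|\leq2m$, and $|dx_i/dt-V_i|\leq e^{-m}$ at all times.

(ii) Each trajectory is regular with margin $e^{-m^4}$. It has at most $2^m$ collisions, all in the time interval $(-1,1)$, and every disc collides.

(iii) For one of the discs, no list arising from a member of $\calC$ is an initial segment of the list arising from another member.
\end{theorem}

Theorem \ref{records} follows by embedding $\R^2$ in $\R^d$ and, for odd $N$, adding a ball that never collides.

\begin{proof}
Let $\gamma>0$ be a small absolute constant, to be fixed in Step 4. Put
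\begin{align*}
\Omega=\sqrt{3-2\gamma},\qquad K=2^{k+1},\qquad \eps=e^{-k^3},\qquad\delta=\eps^{k+3}.
\end{align*}

\emph{Step 1}. We define a touching configuration. Let $\alpha,\beta$ be the small angles with $\sin\alpha=3\eps/2$ and $\sin\beta=3\eps$. Let $P_0,\dots,P_{k+1}$ be a staircase with unit edges, turning alternately left and right, with $\angle P_{j-1}P_jP_{j+1}=\pi/2+\alpha$. For $1\leq j\leq k$, let $Q_j$ be the point at unit distance from $P_j$ with
\begin{align*}
\angle P_{j+1}P_jQ_j=\pi/2+\beta,\qquad\angle P_{j-1}P_jQ_j=\pi-\alpha-\beta.
\end{align*}
We use the same names for the discs centered at these $m$ points. The pairs $a_j=P_{j-1}P_j$ and $b_j=P_jQ_j$ are the \emph{contacts of level $j$}. Level $k+1$ consists of $a_{k+1}$ alone. The contacts form a tree.

For $\eps=0$ we would have distinct points of a square lattice, and the only other pairs at unit distance would be $Q_jP_{j+2}$. For our $\eps$, the projection of $Q_jP_{j+2}$ on the line $P_jP_{j+1}$ has length $1+\sin\alpha+\sin\beta$. Hence all pairs other than contacts are at distance at least $1+4\eps$.

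Denote the centers by $X_1,\dots,X_m$, translated so that $\sum X_i=0$, and let $V_i=\Omega X_i^\perp$. The motions below will satisfy
\begin{align}\label{spin}
dx_i/dt=V_i+O(\eps^2),\qquad x_i(t)=X_i+tV_i+O(\eps^2)(1+|t|).
\end{align}
The motion $X_i+tV_i$ multiplies all distances by $\sqrt{1+\Omega^2t^2}$. So, under \eqref{spin}, pairs other than contacts have gaps at least $\eps$ at all times.

Let $g_e$ be the gap of a contact $e$. Between collisions, $d^2g_e/dt^2$ is the square of the tangential relative speed divided by $1+g_e$. Suppose that a contact $f\neq e$ collides with approach speed $u$. Then $dg_e/dt$ changes by $u\cos\angle(e,f)$ if $e$ and $f$ share a disc, the angle being measured at that disc. Otherwise it does not change.

\medskip
\emph{Step 2}. We rescale and solve a limiting system. For $e$ of level $j$ let
\begin{align*}
s=t/\delta,\qquad y_e=\delta^{-2}\eps^{k+1-j}g_e .
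\end{align*}
Dots denote derivatives in $s$. In Steps 2--4, $u$ denotes the rescaled approach speed, that is, the value of $-\dot y_f$ just before a collision of $f$. If we use the angles of Step 1 and tangential speeds $\Omega$, and drop terms of order $\eps$, we obtain the following rules.
\begin{itemize}
\item[(R1)] Between collisions, $\ddot y_e=0$ on levels $1,\dots,k$, and $\ddot y_{a_{k+1}}=\Omega^2$.
\item[(R2)] A collision of $a_j$ or $b_j$, $j\leq k$, acts on $(\dot y_{a_j},\dot y_{b_j})$ by $R_a(x,y)=(-x,x+y)$ or $R_b(x,y)=(x+y,-y)$, respectively. A collision of $a_{k+1}$ reverses $\dot y_{a_{k+1}}$.
\item[(R3)] A collision of $a_j$ lowers $\dot y_{a_{j+1}}$ by $3u/2$, and a collision of $b_j$ lowers it by $3u$. We call these changes \emph{kicks}.
\end{itemize}

On levels $1,\dots,k$ the rules have the following solution. Level $j$ has $q_j=3(2^j-1)$ collisions, in the order $b_j,a_j,b_j,\dots,a_j,b_j$, at times spaced $2^{k-j}$ apart and symmetric about $0$. Since $q_j=2q_{j-1}+3$, the collisions of $b_j$ other than the first and the last occur exactly at the collision times of level $j-1$. The vector $(\dot y_{a_j},\dot y_{b_j})$ takes the successive values
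\begin{align*}
(-1,-1),\ (-2,1),\ (2,-1),\ (-2,1),\ (2,-1),\ \dots,\ (2,-1),\ (1,1).
\end{align*}
Indeed, $u=2$ for $a_j$ and $u=1$ for $b_j$, so every kick has size $3$, and $R_b(2,-1)+(-3,0)=(-2,1)$. Each $y_e$ equals once or twice the distance from $s$ to the set of collision times of $e$.

Let $q=q_k$, an odd number. Level $k$ collides at the integers $s$ with $|s|<q/2$. Put
\begin{align*}
\Sigma=\{-q/2,-q/2+1,\dots,q/2\},\qquad\psi(s)=\tfrac32\dist(s,\Sigma)^2,\qquad Y=(y_{a_{k+1}}-\psi)/\gamma .
\end{align*}
All the times mentioned so far lie in $(-3K/4,3K/4)$.

We now start the true system at $s=-K$. The contacts have the directions of Step 1 and the tangential relative velocities given by the $V_i$. On levels $1,\dots,k$ we take $y_e$ and $\dot y_e$ from the above solution. On the last level we take $Y$ and $\dot Y$ from the parabola
\begin{align}\label{start}
\iota-(s+q/2)-(s+q/2)^2,
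\end{align}
where $\iota\in[-1/4,1/4]$ is a parameter. These data can be prescribed freely because the contacts form a tree. We put the center of mass at rest at $0$.

\medskip
\emph{Step 3}. Call the evolution \emph{tame} up to a given time if, so far, $a_{k+1}$ has collided only within distance $1/4$ of $\Sigma$, at most once near each point of $\Sigma$, and with $u\leq1$. We claim that while $s\leq K$ and the evolution is tame, levels $1,\dots,k$ have exactly the collisions of Step 2, with errors at most $\sqrt\eps$ in the times, in the speeds $u$ and in the functions $y_e$.

It suffices to prove this up to the first moment at which the same statement with $1/10$ in place of $\sqrt\eps$ would fail, since the estimate then shows that there is no such moment. Until that moment there are $O(K)$ collisions. Each changes the true velocities by $O(\delta\eps^{-k})=O(\eps^3)$, and the contact directions turn by $O(K\delta)$. So \eqref{spin} holds, and (R1)--(R3) hold with errors $O(\eps)$.

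Suppose that the errors on level $j-1$ are at most $\eta_{j-1}$, where $\eta_0=\eps$. The maps $R_a$ and $R_b$ generate a group of order $6$. Let $R(s)$ be the composition of those applied on level $j$ up to time $s$, and consider the unfolded path $R(s)^{-1}(y_{a_j},y_{b_j})$. It is continuous. Its second derivative consists of the error terms and of the kicks $R(s)^{-1}(-3,0)$. Since $R_b$ fixes $(-3,0)$, it does not matter whether a kick comes just before or just after the nearby collision of $b_j$.

Hence the true and the limiting unfolded paths differ by $O(K^2\eta_{j-1})$. Their derivatives differ by $O(K\eta_{j-1})$, except between the true and the limiting time of a kick; this exception does not affect $\dot y_{b_j}$. Collisions occur when the unfolded path crosses the successive images of the coordinate axes. The limiting path does so with $u\geq1$ and stays away from the origin. So we can take $\eta_j=CK^2\eta_{j-1}$. As $(CK^2)^k\eps\leq\sqrt\eps$ for large $k$, the claim follows.

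\medskip
\emph{Step 4}. We turn to the last contact. The function $\psi$ has second derivative $3$, except that its slope drops by $3$ at each integer $s$ with $|s|<q/2$. By Step 3, between collisions of $a_{k+1}$ the function $Y$ agrees up to $o(1)$, as $k\to\infty$, with a parabola with second derivative $-2$. The derivatives also agree up to $o(1)$ within distance $1/4$ of $\Sigma$. At a collision of $a_{k+1}$ at time $s_0+\tau$, where $s_0\in\Sigma$ and $|\tau|\leq1/4$, we have
\begin{align}\label{bounce}
Y=-\frac{3\tau^2}{2\gamma},\qquad\dot Y_{\rm after}+\dot Y_{\rm before}=-\frac{6\tau}\gamma .
\end{align}

Say that a compact interval $I$ of parameters $\iota$ is \emph{aimed at} $s_0\in\Sigma$ if the following holds. For $\iota\in I$, the evolution is tame up to $s_0-1/4$, and the parabola then followed by $Y$ has value $Y_0\in[-1,1]$ and slope $Y_1\in[-3,-1/2]$ at $s_0$. Moreover, $Y_0\leq-1/5$ at one end of $I$ and $Y_0\geq1/5$ at the other. By \eqref{start}, the interval $[-1/4,1/4]$ is aimed at $-q/2$.

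Let $I$ be aimed at $s_0$. For $|\tau|\leq1/4$, until $a_{k+1}$ collides,
\begin{align*}
y_{a_{k+1}}(s_0+\tau)=\tfrac32\tau^2+\gamma(Y_0+Y_1\tau-\tau^2)+o(1).
\end{align*}
So a collision can occur only with $\tau$ and $u$ of size $O(\sqrt\gamma)$. There is at most one, because the gap is convex between kicks. Thus the evolution is tame up to $s_0+1/4$. The quantity $W=\dot Y(s_0+1/4)+1/2$ is continuous on $I$, since the flow is continuous through grazing binary collisions.

If $\gamma$ is small then at the end where $Y_0\geq1/5$ there is no collision, so $W<0$. At the other end there is a collision with $\tau\leq-c\sqrt\gamma$, so $W>3$ by \eqref{bounce}. Hence for either choice of $p\in\{1,2\}$ there is a compact interval $I'\subset I$ on which $|W-p|\leq1/4$, with $W=p-1/4$ at one end and $W=p+1/4$ at the other.

For $\iota\in I'$ there is exactly one collision of $a_{k+1}$ near $s_0$. By \eqref{bounce} it has $\tau=O(\gamma)$, and $u=\gamma(W-Y_1+o(1))/2\geq\gamma/2$. Afterwards $Y$ follows the parabola
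\begin{align*}
W(s-s_0)-(s-s_0)^2+O(\gamma).
\end{align*}
If $p=2$, this exceeds $1/2$ within distance $1/4$ of $s_0+1$, so there is no collision there. At $s_0+p$ the value is $p(W-p)+O(\gamma)$ and the slope is $W-2p+o(1)$. We fix $\gamma$ small enough for all of the above. Then $I'$ is aimed at $s_0+p$, provided $s_0+p\in\Sigma$. At $s_0=q/2$ we make one last choice, with $p=1$, and stop.

\medskip
\emph{Step 5}. We have obtained a trajectory for every representation of $q$ as an ordered sum of $1$'s and $2$'s. There are at least $2^{\lfloor q/2\rfloor}\geq2^{2^k}$ of them, and they form $\calC$.

All contact gaps are decreasing at $s=-K$ and increasing at $s=K$. By convexity and \eqref{spin}, there are no collisions for $|s|\geq K$. Steps 3 and 4 show that $y_e$ is at least $c$ times the distance from $s$ to the collision times of $e$, that $u\geq c$, and that collisions of the same disc are at least $c$ apart in $s$. In the original variables the margin is at least $c\delta\geq e^{-m^4}$. This and \eqref{spin} give (i) and (ii).

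The list of $P_k$ has exactly $q$ entries other than $P_{k+1}$. It ends with $P_{k+1}$, never contains $P_{k+1}$ twice in a row, and determines the representation of $q$. This gives (iii).
\end{proof}

\section{Steering by two fast discs}\label{steer}

From now on, $k$ and $m$ are as in Theorem \ref{clusters}, and we work with $n=m+2$ discs of radius $r$ in $\T^2$. Let
\begin{align*}
M=4n^8+2,\quad L=M^{10},\quad U=M^{200}+1,\quad\sigma=\frac1{100nML},\quad\Delta=\frac\sigma{10n^2}.
\end{align*}
Note that $\Delta\geq M^{-12}$. We assume that $n$ is large and
\begin{align}\label{radius}
e^{-n}\leq r\leq U^{-3}.
\end{align}
All estimates are uniform in $r$.

We rotate the family $\calC$ so that both coordinates of every $V_i-V_j$, $i\neq j$, are at least $n^{-2}$ in absolute value. This is possible because each pair excludes a set of angles of measure less than $9n^{-2}$. A \emph{cluster} is a member of $\calC$ with lengths multiplied by $2r$ and velocities by $\sigma$. It has margin $\mu=e^{-n^5}$, and its collisions occur at times $|t|<2r/\sigma$.

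Let $\phi(t)=t$ on $[-L,L]$ and $\phi(t+2L)=-\phi(t)$. We define $m$ \emph{slow} and two \emph{fast reference paths} in $\R^2$:
\begin{align*}
Z_i(t)=\sigma\phi(t)V_i,\qquad Z_{F}(t)=(\tfrac14,\tfrac34)+t(U+M,1),\qquad Z_{G}(t)=(\tfrac14,\tfrac34)+t(1,U).
\end{align*}
We have $|Z_i|\leq1/(50M)$ and $Z_F-Z_G=tw_0$, where $w_0=(U+M-1,1-U)\in M\Z^2$.

The pairs $(F,i)$, $(G,i)$ and $(F,G)$ are called \emph{fast pairs}. To them we attach the linear forms $\lambda(x,y)=y$, $x$ and $x+y$, respectively. The lines on which $\lambda$ is an integer are the \emph{rows} of the pair; they cover $\Z^2$. A collision of a fast pair $(a,b)$ is \emph{scheduled} whenever $Z_a-Z_b$ crosses a row.

Thus $(F,G)$ is scheduled at the multiples of $1/M$. Each $(F,i)$ is scheduled once within $1/(50M)$ of every point $t_0\in1/4+\Z$, and each $(G,i)$ once within $1/(50M)$ of every point $t_0\in3/4+\Z$. These points $t_0$ lie midway between multiples of $1/M$. Two times scheduled near the same $t_0$ differ by at least $\sigma|\phi(t_0)|/(2n^2)$. We draw two conclusions.
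\begin{itemize}
\item[(S1)] Scheduled times are at least $\Delta$ apart. Where $|\phi|\geq L/3$, they are at least $M^{-2}$ apart.
\item[(S2)] Two consecutive scheduled pairs share $F$ or $G$. The lines spanned by their relative velocities make an angle close to $0$ or to $\pi/4$.
\end{itemize}

Scheduled collisions will be nearly head-on. At each of them, but not in clusters, we let the two discs exchange names. The path in $\R^2$ followed by a name is a \emph{track}. At a scheduled collision both tracks jump by $2r$, and their relative position is at distance $2r$ from a point of $\Z^2$ on the prescribed row. Let $2r\sin\theta$, $|\theta|<\pi/2$, be the signed distance of this point from the incoming line of relative motion. The collision preserves the sum of the velocities of the two tracks and rotates their difference by $2\theta$.

\begin{lemma}\label{rows}
Suppose that the tracks are piecewise linear, with velocities within $1/10$ of the reference velocities, and jump only at scheduled collisions. Suppose that no track has another breakpoint within time $\Delta/2$ of one of its scheduled collisions. If a fast pair has a scheduled collision on some row, then its relative position comes within $3r$ of the lattice points of that row only while moving straight to or from that collision.
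\end{lemma}

\begin{proof}
The form $\lambda$ of the relative position increases at rate at least $1/2$, apart from jumps of size $O(r)$, of which there are $O(1)$ in any time interval of length $\Delta$. Since $r\ll\Delta$, the times at which the relative position is within $3r$ of the row lie in an interval of length $O(r)$. In this interval it moves by $O(Ur)<1/2$, and the only breakpoint is the given collision.
\end{proof}

\begin{lemma}\label{forward}
At time $0$, let $m$ discs have the positions and velocities of a cluster. Let $F$ and $G$ have centers $(\frac14,\frac34)\pm rw_0/|w_0|$, the reference total momentum, and relative velocity $w_0$ rotated by $2\vartheta$. There is $\vartheta$ with $|\vartheta|\leq U^{-n^8}$ such that the following holds from time $0$ through the collision scheduled at time $L$. The collisions are exactly those of the cluster and the scheduled ones. The latter have approach speeds at least $U/2$. The positions and velocities of the tracks are within $U^{-1/3}$ of the reference ones.
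\end{lemma}

\begin{proof}
Let $\Theta=U^{-3/2}$ and $\theta_0=\vartheta$. Let $\theta_j$ be the angle at the $j$-th scheduled collision after time $0$. Primes denote derivatives in $\vartheta$. We construct intervals $[-\Theta,\Theta]=I_0\supset I_1\supset\cdots$ with these properties. For $\vartheta\in I_j$, the first $j$ scheduled collisions take place, with no unwanted collision before them, and
\begin{align}\label{cone}
|\theta_i|\leq\Theta,\qquad|\theta_i'|\geq U|\theta_{i-1}'|,\qquad1\leq i\leq j.
\end{align}
Moreover, $\theta_j$ maps $I_j$ onto $[-\Theta,\Theta]$.

Suppose that $I_j$ is given. We have $j=O(ML)$, and each scheduled collision changes the velocities of the tracks by $O(U^{-1/2})$. So the tracks, continued linearly after the $j$-th scheduled collision, differ from the reference paths by $O(ML^2U^{-1/2})=o(U^{-1/3})$ in position and velocity. In particular, a fast pair can come near a row only within time $O(U^{-1/3})\ll\Delta$ of the scheduled time. By Lemma \ref{rows}, fast pairs have no unwanted collisions before the next row is reached. Slow tracks follow the cluster until time $1/5$, and later they are at least $\sigma t/2\gg r$ apart.

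Consider the next scheduled pair and its row. At the parameter where $\theta_j=0$, choose the lattice point of this row closest to the line of relative motion. Keep this point fixed, and let $D(\vartheta)$ be its signed distance from that line. The line makes an angle $O(M/U)$ with the row, so $D=O(M/U)$ where $\theta_j=0$.

Up to sign, $D'$ is the component, normal to the line, of the derivative of the relative position at the time of closest approach. At a collision, the vector of derivatives of positions at a fixed time undergoes an orthogonal map, namely the reflection in configuration space followed by the exchange of names. The vector of derivatives of velocities also undergoes an orthogonal map. After that, $\pm\theta_i'w_i^\perp$ is added on the two tracks, where $w_i$ is their outgoing relative velocity. By \eqref{cone}, the terms with $i<j$ contribute $O(L|\theta_j'|)$ to $D'$. By (S1) and (S2), the term with $i=j$ contributes at least $cU\Delta|\theta_j'|$ in absolute value. Hence
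\begin{align*}
|D'|\geq cU\Delta|\theta_j'|\qquad\text{on }I_j.
\end{align*}
So $D$ is monotone, and it changes by at least $cU\Delta\Theta\gg M/U$ on each side of the parameter where $\theta_j=0$. We let $I_{j+1}$ be the interval where $|D|\leq2r\sin\Theta$. There $D=2r\sin\theta_{j+1}$, so $|\theta_{j+1}'|\geq|D'|/(2r)\geq U|\theta_j'|$. This completes the induction.

The first $n^8$ scheduled collisions are between $F$ and $G$. For $\vartheta=0$ they are exactly head-on, at the lattice points $iw_0/M$, and these are the points chosen above. So $0\in I_{n^8}$. By \eqref{cone}, this interval has length at most $2\Theta U^{-n^8}$.
\end{proof}

The same proof works backwards in time, with the initial centers of $F$ and $G$ interchanged. It also works around each time $2lL$, $l\in\Z$, with the cluster rotated by $l\pi$.

\section{A lower bound on the entropy}\label{join}

For $v\in\R^2$, let $p(v)=(v,-|v|^2/2)\in\R^2\times\R$. A quantity is \emph{negligible} if it is $O(e^{-cn^7})$.

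We will consider approximate trajectories made of all the scheduled collisions and, for each $l\in\Z$, the collisions of a translated cluster, rotated by $l\pi$ and placed at the scheduled time $2lL$. \emph{Block} $j$ consists of the collisions scheduled in $(2j-1,2j+1]$, together with the cluster at $2j$ if there is one. Its \emph{anchor} is the collision of $(F,G)$ scheduled at $2j-1$, which belongs to block $j-1$.

Each collision $\alpha$ has a time $t_\alpha$, a unit normal $\nu_\alpha$ and centers $x_\alpha\pm r\nu_\alpha$. Consecutive collisions of a track are joined by a straight \emph{flight} $e$, with duration $T_e$ and velocity $v_e$. A flight also carries \emph{nominal velocities} $v_e^-$ at its start and $v_e^+$ at its end. It is \emph{defective} unless $v_e^-=v_e=v_e^+$.

\begin{definition}\label{chain}
Such an object is a \emph{chain} if it satisfies the following conditions.

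(i) At every collision $\alpha$, the nominal velocities obey the collision law with some approach speed $u_\alpha$. In a cluster they are the velocities of that cluster. At scheduled collisions, $u_\alpha\geq U/2$.

(ii) All velocities are within $o(1)$ of the reference ones. Scheduled collisions lie on their prescribed rows. The times between consecutive ones are within $O(U^{-1/3})$ of those in the schedule.

(iii) Each defective flight has both ends in one block. The sum of $p(v_e^+)-p(v_e^-)$ over the defective flights of any block is zero.

(iv) The object is invariant under a translation of $\T^2\times\R$ that shifts the blocks by a positive multiple of $2L$.
\end{definition}

We perturb a chain by moving each $(x_\alpha,t_\alpha)$ and replacing $\nu_\alpha$ with a vector $\wt\nu_\alpha$ in the closed unit disc. The new flights have durations $\wt T_e$ and velocities $\wt v_e$. Let $(\xi_\alpha,\tau_\alpha)$ be the displacement of $(x_\alpha,t_\alpha)$ minus that of the anchor of its block. Let $z_j$ be the collection of all $(\xi_\alpha,\tau_\alpha,\wt\nu_\alpha-\nu_\alpha)$ in block $j$. The $z_j$ are independent variables, and they determine the perturbation up to a translation. We restrict $z_j$ to the compact convex set $\calD_j$ given by $|\wt\nu_\alpha|\leq1$ and
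\begin{align}\label{domain}
|\xi_\alpha|+U|\tau_\alpha|\leq1\ \text{ for scheduled }\alpha,\qquad|\xi_\alpha|+|\tau_\alpha|\leq e^{-n^6}\ \text{ in clusters}.
\end{align}
Then $T_e/2\leq\wt T_e\leq1$. Let $\|z_j\|$ be the maximum of $|\xi_\alpha|+U|\tau_\alpha|+r|\wt\nu_\alpha-\nu_\alpha|$ over the scheduled collisions of block $j$.

Let $\zeta_e^-,\zeta_e^+\in\R^2\times\R$ be the displacements of the start and the end of a flight $e$. Summing over the flights that end in block $j$ and the collisions of block $j$, we put
\begin{align*}
B_j&=\sum_e\tfrac12\wt T_e|\wt v_e-v_e|^2+\sum_\alpha2ru_\alpha(1-\wt\nu_\alpha\cdot\nu_\alpha),\\
\ell_j&=\sum_e\Big(\big(p(v_e)-p(v_e^+)\big)\cdot\zeta_e^+-\big(p(v_e)-p(v_e^-)\big)\cdot\zeta_e^-\Big).
\end{align*}
If $\zeta_e^+-\zeta_e^-=(\xi,\tau)$ then the term of $e$ in $B_j$ equals
\begin{align}\label{strain}
\frac{|\xi-\tau v_e|^2}{2(T_e+\tau)}.
\end{align}
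This is a convex function of $(\xi,\tau)$, with gradient $p(\wt v_e)-p(v_e)$. The term of $\alpha$ is linear and at least $ru_\alpha|\wt\nu_\alpha-\nu_\alpha|^2$. By Definition \ref{chain} (iii), $\ell_j$ is a linear function of $z_j$ alone. We call $f_j=\max_{\calD_j}|\ell_j|$ the \emph{defect} of block $j$.

\begin{lemma}\label{shadow}
Every chain has a periodic perturbation with $z_j\in\calD_j$ such that, for all $j$,
\begin{align}
\|z_j\|^2&\leq CM^2(B_j+rB_{j-1}),\label{rigid}\\
B_j&\leq2\sum_{i\in\Z}f_i\exp\big(-|i-j|/(4M^4)\big).\label{decay}
\end{align}
Suppose that for this perturbation all inequalities \eqref{domain} are strict, and that $|\wt v_e-v_e^\pm|<u_\alpha/2$ whenever $e$ is adjacent to $\alpha$. Then all $\wt\nu_\alpha$ are unit vectors and the velocities $\wt v_e$ obey the collision law at every collision.
\end{lemma}

\begin{proof}
\emph{Step 1}. We prove \eqref{rigid} for every perturbation with $z_i\in\calD_i$ for all $i$. Let $\be=(1,0)$ for the track $F$, $\be=(0,1)$ for $G$, and $\be=0$ for slow tracks, so that $|v_e-U\be|\leq2M$. For a scheduled collision $\alpha$ of block $j$ on a given track, consider the vector $\xi_\alpha-U\tau_\alpha\be$; at the anchor take it to be $0$. By \eqref{strain}, along a flight joining two of these collisions the vector changes by at most
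\begin{align*}
\eta=C(B_j+rB_{j-1})^{1/2}+CM\|z_j\|/U.
\end{align*}
Here $B_{j-1}$ accounts for the normal of the anchor. Each fast track has $O(M)$ flights in the block, starting from the anchor, so the vector is $O(M\eta)$ on both fast tracks.

At a collision of $(F,G)$ this gives $|\xi_\alpha|+U|\tau_\alpha|=O(M\eta)$. The four scheduled collisions of a slow track in the block form two pairs. Each pair consists of a collision $\alpha$ with $F$ and a collision $\beta$ with $G$, joined by one flight. The vectors
\begin{align*}
U\tau_\alpha(1,0),\qquad\xi_\alpha,\qquad\xi_\beta,\qquad U\tau_\beta(0,1)
\end{align*}
are within $O(M\eta)$ of each other, so all of them are $O(M\eta)$. Hence $\|z_j\|\leq CM\eta$. Since $M^2\ll U$, this proves \eqref{rigid}.

\medskip
\emph{Step 2}. Minimize the sum of $B_j+\ell_j$ over one period, among sequences $z_j\in\calD_j$ with the period of the chain. The minimizer satisfies the first order condition in each variable $z_j$. By convexity, no change of finitely many $z_j$ within the sets $\calD_j$ decreases the formal sum over all $j\in\Z$.

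We use the hole-filling argument of \cite{Wid71}. Fix $j$, and let $S_l$ and $\Phi_l$ be the sums of $B_i$ and $f_i$ over $|i-j|\leq l$. Replace $z_i$ with $0$ for $|i-j|\leq l$. All terms belonging to these blocks vanish, except for those of the $n$ flights entering block $j-l$. The only other terms that change are those of the $n$ flights entering block $j+l+1$. These $2n$ flights join scheduled collisions and last at least $c/M$. So minimality, \eqref{strain} and \eqref{rigid} give
\begin{align*}
S_l\leq CnM\big(\|z_{j-l-1}\|^2+\|z_{j+l+1}\|^2\big)+\Phi_l\leq\tfrac12M^4(S_{l+2}-S_l)+\tfrac12S_l+\Phi_l.
\end{align*}
With $\kappa=M^4/(1+M^4)$, this reads $S_l\leq\kappa S_{l+2}+2(1-\kappa)\Phi_l$. By periodicity, $S_l$ grows at most linearly. Iterating, we obtain
\begin{align*}
B_j=S_0\leq2(1-\kappa)\sum_{l\geq0}\kappa^l\Phi_{2l}\leq2\sum_if_i\kappa^{|i-j|/2},
\end{align*}
which implies \eqref{decay}.

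\medskip
\emph{Step 3}. The gradient of the formal sum is $p(\wt v_e)-p(v_e^+)$ with respect to $\zeta_e^+$, and $p(v_e^-)-p(\wt v_e)$ with respect to $\zeta_e^-$. If the inequalities \eqref{domain} are strict, we may move a single collision in any direction of space and time. The nominal terms cancel by Definition \ref{chain} (i). So the new velocities conserve momentum and energy at every collision.

Let $J$ be the new velocity jump of the disc on the side $+r\wt\nu_\alpha$ of the collision $\alpha$. By assumption, $|J-u_\alpha\nu_\alpha|<u_\alpha$, so $J\neq0$. The gradient with respect to $\wt\nu_\alpha$ is
\begin{align*}
-2r(J-u_\alpha\nu_\alpha)-2ru_\alpha\nu_\alpha=-2rJ.
\end{align*}
Minimality over the unit disc forces $\wt\nu_\alpha=J/|J|$. Conservation of energy now says that $|J|$ is the approach speed. This is the collision law.
\end{proof}

\begin{lemma}\label{negl}
Suppose that $B_{j-1}$, $B_j$ and all $|v_e^\pm-v_e|$ in block $j$ are negligible. Then all entries of $z_j$ are negligible, and so is $\wt v_e-v_e$ for each flight ending in block $j$.
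\end{lemma}

\begin{proof}
We have $T_e,u_\alpha,r\geq\mu=e^{-n^5}$. So the definition of $B_j$ takes care of velocities and normals, and \eqref{rigid} takes care of scheduled collisions.

It remains to consider a cluster. To each end of a flight adjacent to it we attach the vector $\xi_\alpha-\tau_\alpha v$, where $\alpha$ is the collision and $v$ the nominal velocity at that end. These vectors are negligible at the scheduled collisions preceding the cluster. By \eqref{strain}, they change negligibly along a flight. At a collision, the sum of their squared lengths over the two discs is preserved, by conservation of momentum and energy. There are at most $2^n$ collisions, so all the vectors are negligible. The two incoming vectors at $\alpha$ differ by at least $u_\alpha|\tau_\alpha|$. Hence $\tau_\alpha$ is negligible, and then so is $\xi_\alpha$.
\end{proof}

The positions and velocities of a member of $\calC$ at times $\pm1$ form a point of a cube of side $O(n)$ in $\R^{8m}$. Divide this cube into $\exp(O(n^9))$ cells of diameter $e^{-n^8}$. One cell contains a subfamily $\calC'\subset\calC$ with
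\begin{align}\label{count}
\log|\calC'|\geq2^{k-1}=2^{n/2-3}.
\end{align}

\begin{theorem}\label{horseshoe}
Assume \eqref{radius}. For every periodic sequence $\omega=(\omega_l)_{l\in\Z}$ in $\calC'$, there is a regular trajectory $\Gamma_\omega$ of $n$ discs in $\T^2$ whose collisions are the scheduled ones and, in block $lL$, those of $\omega_l$, with the same lists. These trajectories have a common positive margin. Each block lasts at most $3$ units of time, and the fast tracks have speeds $(1+o(1))U$ while the slow ones have speeds $o(1)$.

Moreover, there is a trajectory $\Gamma$, with $2L$ different blocks up to translation, such that in every block the centers of $\Gamma_\omega$ stay within $o(r)$ of those of a space-time translate of $\Gamma$. The total momenta of $\Gamma_\omega$ and $\Gamma$ differ negligibly.
\end{theorem}

\begin{proof}
\emph{Step 1}. We construct $\Gamma$. Fix $\omega_*\in\calC'$. Apply Lemma \ref{forward} to its cluster, forwards and backwards, around times $0$ and $2L$, and repeat with period $4L$. From the piece around $2lL$ keep the cluster and the collisions scheduled in $(2lL-L,2lL+L]$. Join consecutive pieces by straight flights along the reference paths. As nominal velocities take those of the pieces, except at the head-on collisions of $(F,G)$ at times $2lL$, where we take the reference velocities.

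All the forward and backward pieces have the same total momentum and energy, so Definition \ref{chain} (iii) holds and we have a chain. Near time $2lL$, four flights are defective, by $O(U^{1-n^8})$. The defect of that block is negligible. Near an odd multiple of $L$, the differences $v_e^\pm-v_e$ are $O(MU^{-1/3})$ on two fast flights and $O(n\sigma)$ on $m$ slow flights. By \eqref{domain}, the defect of that block is $O(MU^{-1/3}+n^2\sigma)\leq1/L$. All other defects are zero.

We apply Lemma \ref{shadow}. Call block $j$ \emph{near} if $|\phi(2j)|\leq L/2$, and \emph{far} otherwise. A near block is at least $L/4$ blocks away from all odd multiples of $L$, and $L/M^4=M^6$. By \eqref{decay} and Lemma \ref{negl}, it is perturbed negligibly. In a far block, $B_j\leq C/L$. By \eqref{rigid} and (S1), $\|z_j\|$ and the changes of velocities are then $O(M^{-4})$. So the last assertion of Lemma \ref{shadow} applies, and all collisions obey the collision law.

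We must check that there are no other contacts. For fast pairs this is Lemma \ref{rows}, because every row carries a scheduled collision. Next consider two slow tracks within time $1/5$ of a cluster. Within time $\mu/3$ of one of their collisions, they move straight to or from it with approach speed at least $\mu/2$. At the other such times their gap is at least $\mu^2/4$, since the cluster has margin $\mu$ and is perturbed negligibly. Away from clusters, the slow tracks of the chain are at least $\sigma|\phi|/2\geq\sigma/10$ apart. Their relative positions change by $O(r)$ in near blocks and by $O(M^{-4})\ll\sigma L$ in far blocks. Thus we have a regular trajectory $\Gamma$.

\medskip
\emph{Step 2}. Given $\omega$, we form a new chain. Keep the scheduled collisions of $\Gamma$, with the velocities of $\Gamma$ as nominal velocities. In block $lL$ insert the cluster of $\omega_l$, in the place which the cluster of $\omega_*$ occupied relative to the anchor in the first chain.

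The only defective flights are those joining clusters to scheduled collisions. They last at least $1/5$. By Step 1 and the choice of $\calC'$, the differences $v_e^\pm-v_e$ are negligible. Definition \ref{chain} (iii) holds because both $\Gamma$ and the new cluster conserve the momentum and energy of the slow tracks between these scheduled collisions.

By Lemmas \ref{shadow} and \ref{negl}, a perturbation that is negligible in every block turns this chain into a motion obeying the collision law. Other contacts are excluded as in Step 1, with a margin independent of $\omega$. The comparison with $\Gamma$ follows, since by Theorem \ref{clusters} (i) two clusters from $\calC'$ stay within $O(re^{-m})$ of each other while their collisions take place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1}. Assume \eqref{radius}. We pass to the center of mass frame of each $\Gamma_\omega$, translate so that the sum of the centers is $0\in\T^2$, and rescale time to normalize the trajectory. Consecutive clusters are then at most $9LU$ units of time apart, and there is still a common margin $\mu_0>0$. We start all trajectories at the anchor of block $0$, with the same assignment of labels to tracks. From there on labels follow the discs.

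If two of these trajectories stay $\eta$-close, then a collision in one forces a collision of the same pair in the other within time $2\eta/\mu_0$. So for small $\eta$, depending only on $\mu_0$, they have the same lists, up to truncation at the end. By Theorem \ref{clusters} (iii), this fails at the first cluster where the two sequences differ. Hence $S(9LU(l+1),\eta)\geq|\calC'|^l$ for all $l$, and \eqref{count} gives
\begin{align}\label{lower}
h(n,r,2)\geq\frac{2^{n/2}}{72LU}.
\end{align}

\medskip
\emph{Step 2}. We add balls at rest. Identify $\T^2$ with $\T^2\times\{0\}\subset\T^d$, and put $\Gamma$ in its center of mass frame, with the sum of the centers equal to $0$. The spatial translations in Theorem \ref{horseshoe} then lie within $o(r)$ of $n^{-1}\Z^2$. So the centers of all the $\Gamma_\omega$ stay within distance $r$ of a fixed union of $2Ln^3$ curves, each of length $O(U)$.

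Let $\varrho<\varrho'<\varrho_d$. For small $r$, the torus contains disjoint closed balls of radius $r$ with total volume at least $\varrho'$. Delete those whose centers are within $4r$ of the curves. Their number is at most $C_dLn^3U/r$, which is $o(r^{-d})$ by \eqref{radius}. The remaining balls have total volume at least $\varrho$ and are never hit. Hence the right hand side of \eqref{lower} is a lower bound for $h(N,r,d)$ whenever $N\geq n$ and the $N$ balls have total volume at most $\varrho$.

For large $n$ we have $U^3\leq n^{4801}$. Let $A=5000$. The lower bound in (i) follows by taking $n$ to be the even number among $N$ and $N-1$. In (ii), $r$ is a constant multiple of $N^{-1/d}$, and we take $n$ to be the largest even number not exceeding $r^{-1/4801}$.

\medskip
\emph{Step 3}. For the upper bound in (i) we insert \eqref{burdzy} into the argument of \cite{BFKent}. By a small perturbation we may restrict attention to generic trajectories. During a time interval of length $1/(100N)$, each group of balls connected by collisions has diameter less than $1/4$, so its motion lifts to $\R^d$. Hence there are at most $100N^2\Col(N,d)$ collisions per unit of time.

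Lift a trajectory to $\R^{Nd}$, starting in the unit cube. It is a billiard trajectory outside convex cylinders, each indexed by a pair of balls and a lattice vector. The lattice vectors are determined by the pairs and by the positions, known to accuracy $1/10$, at the multiples of $1/10$. So for $T\geq1$ at most $\exp(C_dN^3\Col(N,d)T)$ sequences of cylinders occur on $[0,T]$.

Two trajectories with the same sequence of cylinders unfold to geodesics of one $\mathrm{CAT}(0)$ space, obtained by gluing copies of $\R^{Nd}$ along these cylinders \cite{BFKcol,BFKent}. They start in the same copy and end in the same copy. By convexity of distance, their distance on $[0,T]$ never exceeds the larger of their distances at times $0$ and $T$. Thus each sequence contributes to $S(T,\eta)$ at most a polynomial in $T$, and
\begin{align}\label{upper}
h(N,r,d)\leq C_dN^3\Col(N,d).
\end{align}
Now we apply \eqref{burdzy}.
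\end{proof}

\section{Comparison with earlier results}\label{comp}

\begin{remark}\label{compare}
(i) The method of \cite{BFKent} charges a positive amount of entropy to every collision that could possibly occur. Theorem \ref{main} (i) shows that the resulting bound cannot be replaced with a subexponential one. In that range of radii it gives
\begin{align*}
\log h(N,r,d)=N^{1+o(1)}.
\end{align*}

(ii) The rate $2^{N/2}$ is the rate obtained for the number of collisions in \cite{BI,Qiu}. We do not determine where $\log h$ lies between the orders $N$ and $N\log N$. By \eqref{upper}, a larger exponential rate in Theorem \ref{main} (i) would improve those lower bounds for $\Col(N,d)$. The papers \cite{BI,Qiu} exhibit one long collision sequence; Theorem \ref{records} gives doubly exponentially many. By \eqref{burdzy}, the number of records is at most $\exp(N^{C_dN})$.

(iii) In the thermodynamic limit one fixes the diameter, the density and the energy per ball. Passing to diameter $1$ and mean square speed $1$ multiplies the entropy by $2r\sqrt N$, a constant times a power of $N$. So, by Theorem \ref{main} (ii), the topological entropy per particle tends to infinity at every density $\varrho\in(0,\varrho_d)$. This contrasts with the finite value predicted for the Kolmogorov--Sinai entropy per particle in \cite{BDPD97}.

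(iv) Our trajectories have a common margin. The closure of the set of their time shifts is therefore a compact invariant set of regular trajectories, on which the flow is continuous. The lower bounds hold for the classical topological entropy of the flow on this set. By the variational principle, they also hold for the supremum of the entropies of invariant probability measures carried by regular trajectories.
\end{remark}

\end{document}
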